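\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Af{\mathbb A_f}
\def\A{\mathcal A}
\def\OO{\mathcal O}
\def\GG{\mathbf G}
\def\VV{\mathbf V}
\def\YY{\mathbf Y}
\def\RR{\mathbf R}
\def\bs{\backslash}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mass}{mass}

\title[Ramanujan quotients of buildings]{Non-existence of Ramanujan quotients for buildings of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first result of the paper is a negative answer to the question whether every Bruhat--Tits building has a finite Ramanujan quotient. If a simple group over a non-archimedean local field has absolute rank at least $48$ and its building has such a quotient, then the group is of type $A$. No condition is imposed on the lattice or on the field.

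The second result concerns $Sp(2n,F)$. Here there is no Ramanujan quotient as soon as $n\geq5$. Moreover, each finite quotient carries a non-trivial unramified representation all of whose exponents are within $4$ of those of the trivial representation. This uses Tadi\'c's principle that the exponents of a unitarizable representation have no gaps. Thus the bound on the spectrum imposed by unitarity alone is almost attained by every single lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of $F$-points of a connected absolutely almost simple group over a non-archimedean local field $F$, and let $\mathcal B$ be its Bruhat--Tits building. A cocompact lattice $\Gamma\subset G$ gives a finite complex $\Gamma\bs\mathcal B$. This complex is called Ramanujan if each infinite-dimensional irreducible subrepresentation of $L^2(\Gamma\bs G)$ with a non-zero Iwahori-fixed vector is tempered. The original definition \cite{CSZ,Li,LSV} asks this only of unramified representations, that is, only of the Hecke operators on vertices. We shall show that even this weaker condition fails.

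For trees these quotients are the Ramanujan graphs of \cite{LPS}. In higher rank they were constructed for $PGL(n)$ in \cite{Li,LSV}, for its inner forms in \cite{Fi}, and for unitary groups in \cite{DMZ}. All these groups have absolute type $A$. The definition makes sense for every type, and much of the theory has been developed in that generality (see \cite{Fi,Ka,LLP} and the survey \cite{Lu}). To our knowledge it has remained open whether the other buildings of higher rank have Ramanujan quotients.

It has long been known that the naive Ramanujan conjecture fails for classical groups \cite{HPS}. The result closest to ours is that of M.~Burger, J.-S.~Li and P.~Sarnak \cite{BLS}: for a rational subgroup $H$, the spectrum of $L^2(G/H)$ lies in the closure of the union of the spectra of the congruence subgroups. This excludes sufficiently deep congruence subgroups of a fixed arithmetic group. It does not exclude a given lattice, or a family in which the level, the form or the number field is chosen so as to avoid the non-tempered spectrum. For $U(3)$, where the naive conjecture also fails, such choices do give Ramanujan quotients \cite{EP}.

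To state the results we need some notation. For an irreducible unramified representation $\pi$, let $||\pi||$ be the dominant real part of its Satake parameter (see the second section). It vanishes if $\pi$ is tempered. For the trivial representation it is the half-sum $\rho=(\rho_1,\rho_2,\dots)$ of the positive roots, which is $(n,n-1,\dots,1)$ for $Sp(2n,F)$. As in \cite{T}, we write $x\leq_s y$ if $x_i\leq y_i$ for all $i$, and $x\leq_w y$ if the same holds for all the partial sums. Unitarity alone gives the following upper bound (\cite{T}, Theorem 1.5).

\begin{theorem}\label{upper}
{\rm (M.~Tadi\'c)} Suppose that $\mathrm{char}(F)\neq2$ and $n\geq2$. Each non-trivial irreducible unitarizable unramified representation $\pi$ of $Sp(2n,F)$ satisfies
$$
||\pi||\leq_w(n-1,\dots,1,0)\qquad\text{and}\qquad ||\pi||\leq_s(n-1,\dots,1,\tfrac12).
$$
\end{theorem}

The first bound is attained in the automorphic dual, which takes all congruence subgroups together (see \cite{T}). We prove lower bounds which hold for each lattice separately.

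\begin{theorem}\label{main}
Let $G$ be of absolute type $B_r$, $C_r$ or $D_r$ with $r\geq48$, and let $\Gamma$ be a cocompact lattice in $G$. Then $L^2(\Gamma\bs G)$ contains an infinite-dimensional irreducible unramified representation $\pi$ such that
$$
||\pi||_1\geq\rho_1-16>0 .
$$
In particular, $\Gamma\bs\mathcal B$ is not Ramanujan. If $G$ is the split group $SO(2r+1,F)$, one can choose $\pi$ with $\rho-(8,\dots,8)\leq_s||\pi||$.
\end{theorem}

Therefore, in absolute rank at least $48$ only groups of type $A$ have Ramanujan quotients. For split symplectic groups we can go much further down.

\begin{theorem}\label{sp}
Let $G$ be $Sp(2n,F)$ or $PGSp(2n,F)$ with $n\geq5$, and let $\Gamma$ be a cocompact lattice in $G$. Then $L^2(\Gamma\bs G)$ contains an infinite-dimensional irreducible unramified representation $\pi$ such that
$$
(n-4,n-5,\dots,1,0,0,0,0)\leq_s||\pi||\leq_s(n-1,n-2,\dots,1,\tfrac12).
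$$
In particular, $\Gamma\bs\mathcal B$ is not Ramanujan.
\end{theorem}

For example, each finite quotient of the building of $Sp(32,F)$ carries a non-trivial representation with $(12,11,\dots,1,0,0,0,0)\leq_s||\pi||$, while the Ramanujan condition asks for $||\pi||=0$. The bound $n\geq5$ is sharp, since for $n=4$ there are lattices for which the only unramified constituent of $L^2(\Gamma\bs G)$ is trivial (Remark \ref{four}). The number $48$ is only what our construction needs. We do not decide the existence of infinite Ramanujan families for the remaining classical groups of small rank, or for the exceptional groups.

The proofs go as follows. By the arithmeticity theorem, $\Gamma$ comes from a definite form over a number field, and the vertices of $\mathcal B$ give orders in the endomorphism algebra of that form. We count the self-adjoint idempotents of a small rank in these orders. The count is $\Gamma$-invariant, even if $\Gamma$ is a maximal lattice containing similitudes. We show that it is never constant, and that each of its spectral components has one large exponent. This already rules out the Ramanujan property. To control the other exponents we use the main idea of \cite{T} (and of \cite{T09}): a gap between the exponents of a unitarizable representation would produce an unbounded complementary series. In \cite{T} this gives upper bounds. We read it in the other direction, so that one large exponent forces a whole string of them.

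Several ingredients are classical. The counting function is a coefficient of a theta series, and its local analysis is in the spirit of \cite{Ra,Sa}. Lemma \ref{commute} is a form of the Eichler--Kneser theorem on orthogonal decompositions \cite{Kn}. Mass formulas have often been used to find lattices with few summands or symmetries (see \cite{Ba}), and Hecke operators on the even unimodular lattices of ranks $16$ and $24$ are studied in \cite{CL}.

The second section fixes notation, and the third contains the local bounds. In the fourth section we attach the counting function to a lattice. Theorems \ref{main} and \ref{sp} are proved in the fifth and the sixth section.

\section{Notation}

The groups in our theorems have no cocompact lattices if $\mathrm{char}(F)>0$ (see Theorem \ref{arith}). So from now on $\mathrm{char}(F)=0$. We denote by $|\ |$ the normalized absolute value of $F$, by $q$ the cardinality of its residue field, and by $\varpi$ a uniformizer.

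Let $\Delta$ be $F$ or the quaternion division algebra over $F$, with its standard involution $x\mapsto\bar x$. Let $V$ be a right $\Delta$-space of dimension $m$ with a non-degenerate $\epsilon$-Hermitian form $h$, where $\epsilon=\pm1$. Put
$$
\kappa=\dim_F\Delta,\qquad \kappa'=\dim_F\{x\in\Delta;\ x+\epsilon\bar x=0\}.
$$
Each group of type $B_r$, $C_r$ or $D_r$ with $r\geq5$ is isogenous to the connected isometry group of such a space. The points of its adjoint group are represented by similitudes of $V$. Hence $G$ acts on the subspaces of $V$, and by conjugation on $\End_\Delta(V)$.

A Witt basis consists of isotropic vectors $e_1,f_1,\dots,e_\ell,f_\ell$ with $h(e_i,f_i)=1$, such that the planes $e_i\Delta\oplus f_i\Delta$ are mutually orthogonal and their orthogonal complement $V_0$ is anisotropic. It determines a maximal split torus $A$ of $G$, and a minimal parabolic subgroup $P=MN$ which stabilizes the flag of the spaces $e_1\Delta\oplus\dots\oplus e_i\Delta$. Let $\varepsilon_i(t)$ be the isometry which multiplies $e_i$ by $t\in F^\times$, multiplies $f_i$ by $t^{-1}$, and is the identity on the orthogonal complement of these two vectors. The $\varepsilon_i$ form a basis of $X_*(A)\otimes\R$, and we identify the dual space with $\R^\ell$. Then
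\begin{equation}\label{rho}
\rho_j=\tfrac12\kappa(m-2j)+\kappa'.
\end{equation}
For a character $\chi$ of $M$, define $e(\chi)\in\R^\ell$ by $|\chi(\lambda(t))|=|t|^{\langle e(\chi),\lambda\rangle}$ for $\lambda\in X_*(A)$. Parabolic induction is normalized.

We fix a special parahoric subgroup $K$ of $G$ belonging to the standard case of \cite{Mac}, Chapter V. One of the special vertices always gives this case, and for split $G$ we take $K$ hyperspecial. An irreducible representation $\pi$ is called unramified if $\pi^K\neq0$. It is then a subquotient of some $\Ind_P^G\chi$ with $\chi$ unramified, and the composition factors of its normalized Jacquet module are Weyl conjugates of $\chi$. The dominant conjugate of $e(\chi)$ is denoted by
$$
||\pi||.
$$
Its first coordinate is $\max_j|e(\chi)_j|$. By Macdonald's Plancherel formula (\cite{Mac}, Chapter V), applied to the simply connected cover, $||\pi||=0$ if $\pi$ is tempered.

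Let $\omega$ be the valuation of $\Delta$ with $\omega(F^\times)=\Z$. A norm on $V$ is a function $\alpha:V\to\R\cup\{\infty\}$, finite outside $0$, such that $\alpha(xd)=\alpha(x)+\omega(d)$ and $\alpha(x+y)\geq\min(\alpha(x),\alpha(y))$. It splits along a direct sum if its value on a vector is the minimum of its values on the components. We write $\alpha\perp\beta$ for the split norm on an orthogonal sum with restrictions $\alpha$ and $\beta$. A norm defines an order
$$
\OO(\alpha)=\{a\in\End_\Delta(V);\ \alpha(ax)\geq\alpha(x)\text{ for all }x\in V\}.
$$
A similitude $g$ with multiplier $\mu$ acts by $(g\alpha)(x)=\alpha(g^{-1}x)+\frac12\omega(\mu)$, and $\OO(g\alpha)=g\OO(\alpha)g^{-1}$.

We say that $\alpha$ has parameters $t_1,\dots,t_\ell$ if, for some Witt basis, it splits along $V_0\oplus\bigoplus_i(e_i\Delta\oplus f_i\Delta)$, with each plane further split into its two lines, and
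$$
\alpha(e_i)=t_i,\qquad \alpha(f_i)=-t_i .
$$
By \cite{BT}, in every residual characteristic the building $\mathcal B$ is identified with a set of norms of this kind, compatibly with the action of similitudes.

\section{Bounding exponents from below}

Denote by $X_d$ the space of non-degenerate subspaces of $V$ of dimension $d$.

\begin{lemma}\label{one}
Let $d<\ell$, and let $\pi$ be an irreducible unramified quotient of $C_c^\infty(X_d)$. Then $\pi$ embeds in some $\Ind_P^G\chi$ for which there exist an index $j$ and a real number
$$
s\geq\rho_1-\kappa d
$$
such that $\chi(\lambda(t))=|t|^{-cs}$ for each cocharacter $\lambda=c\,\varepsilon_j$ of $A$. In particular, $||\pi||_1\geq\rho_1-\kappa d$.
\end{lemma}

\begin{proof}
The Jacquet module of $\pi$ has a one-dimensional quotient. So $\pi$ embeds in some $\Ind_P^G\chi$, and there is a non-zero distribution on $X_d$ which transforms under $P$ by $\delta_P^{1/2}\chi$. The space $X_d$ is a finite union of symmetric spaces, and $P$ has finitely many orbits on it (\cite{HW}, \S6). Therefore some orbit $P\cdot U$ carries such a distribution. If $P_U$ is the stabilizer of $U$, this implies
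\begin{equation}\label{modulus}
(\delta_P^{1/2}\chi)(p)=|\det(\mathrm{Ad}(p);\mathfrak p/\mathfrak p_U)|,\qquad p\in P_U,
\end{equation}
where $\mathfrak p$ and $\mathfrak p_U$ are the Lie algebras.

Let $\iota$ be the isometry which is $-1$ on $U$ and $1$ on $U^\perp$. The group $P$ contains a maximal split torus normalized by $\iota$ (\cite{HW}, Lemma 2.4). Moving the Witt basis by an element of $N$, which changes neither $P$ nor the character $\chi$ of $P$, we may assume that $\iota$ permutes the $2\ell$ lines $e_i\Delta$, $f_i\Delta$. Call an index $i$ good if $e_i,f_i\in U^\perp$. If $\iota$ preserves the $i$-th plane and $i$ is not good, then this plane meets $U$. If $\iota$ exchanges two planes, then their sum meets $U$ in dimension two. So at most $d$ indices are not good, and there is a smallest good index $j$. The cocharacter $\varepsilon_j$ fixes $U$.

Put $Z=e_1\Delta\oplus\dots\oplus e_{j-1}\Delta$. We claim that
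\begin{equation}\label{Z}
\dim(Z\cap U)\geq\dim(Z\cap U^\perp).
\end{equation}
These two spaces are the eigenspaces of $\iota$ on $Z\cap\iota Z$, which is a sum of lines $e_i\Delta$ with $i<j$. Two lines exchanged by $\iota$ contribute one dimension to each eigenspace. On a line $e_i\Delta$ which it preserves, $\iota$ acts by $\pm1$, and it acts by the same sign on $f_i\Delta$. This sign is $-1$, since $i$ is not good. This proves \eqref{Z}.

Now we compute the sum $\sigma$ of the weights of $\varepsilon_j$ on $\mathfrak p_U$. Let $C=\{e_j,f_j\}^\perp$ and $C_0=C\cap U^\perp$. Then $C=U\perp C_0$ and $Z\subset C$. The weight spaces of $\varepsilon_j$ in $\mathrm{Lie}(G)$ of weights $\pm2$ have dimension $\kappa'$. The one of weight $2$ lies in $\mathfrak p_U$, and the other meets $\mathfrak p$ trivially. The weight spaces of weights $1$ and $-1$ are each identified with $C$, by evaluation at $f_j$ and at $e_j$ respectively. An element $y\in C$ gives an operator commuting with $\iota$ if and only if $y\in C_0$. In weight $1$ this operator preserves the flag if and only if $y\in Z^\perp$, and in weight $-1$ if and only if $y\in Z$. Hence
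$$
\sigma=\kappa\dim(C_0\cap Z^\perp)-\kappa\dim(Z\cap U^\perp)+2\kappa'.
$$
The projection of $Z$ to $C_0$ has dimension $j-1-\dim(Z\cap U)$, and $\dim C_0=m-d-2$. So
$$
\dim(C_0\cap Z^\perp)=m-d-j-1+\dim(Z\cap U).
$$
Using \eqref{rho} and \eqref{Z} we get
$$
s:=\sigma-\rho_j=\rho_1-\kappa d+\kappa\big(\dim(Z\cap U)-\dim(Z\cap U^\perp)\big)\geq\rho_1-\kappa d .
$$
The weights of $\varepsilon_j$ on $\mathfrak p$ add up to $2\rho_j$. Thus \eqref{modulus} gives $\chi(\lambda(t))=|t|^{c(\rho_j-\sigma)}=|t|^{-cs}$.
\end{proof}

We next recall the special case of \cite{T}, Proposition 3.2 (2), which we need. Let $G$ be $Sp(2n,F)$ or the split $SO(2n+1,F)$, and put $b_0=1$ or $b_0=\frac12$ respectively.

\begin{proposition}\label{gap}
{\rm (M.~Tadi\'c)} Let $\pi$ be an irreducible unitarizable subquotient of $\Ind_P^G(\chi_1\otimes\dots\otimes\chi_n)$. Let $b_1>b_2>\cdots$ be the distinct numbers $b\geq0$ for which some $\chi_i$ equals $|\ |^{\pm b}$. If $b_i>b_0$ for some $i\geq1$, then $b_{i+1}$ exists and $b_i-b_{i+1}\leq1$.
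\end{proposition}

The reason is that otherwise $\pi$ is irreducibly induced from the characters above the gap and the rest. Increasing the exponents above the gap then gives an unbounded continuous family of irreducible Hermitian representations. All of them would be unitarizable, which is impossible.

\begin{proposition}\label{all}
Let $G$ be $Sp(2n,F)$ or the split $SO(2n+1,F)$, let $d<n$, and let $\pi$ be an irreducible unitarizable unramified quotient of $C_c^\infty(X_d)$. Then
$$
\rho-(d,\dots,d)\leq_s||\pi|| .
$$
\end{proposition}

\begin{proof}
Here $\kappa=1$, $\ell=n$, $\rho_i=\rho_1-i+1$, and the $\varepsilon_j$ are cocharacters of $A$. By Lemma \ref{one}, some $\chi_j$ equals $|\ |^{-s}$ with $s\geq\rho_1-d$. So $b_1\geq\rho_1-d$. By Proposition \ref{gap} there is a first index $i_0\geq1$ with $b_{i_0}\leq b_0$, and
$$
||\pi||_i\geq b_i\geq b_1-i+1\geq\rho_i-d,\qquad 1\leq i\leq i_0 .
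$$
For $i>i_0$ we have $\rho_i-d\leq b_{i_0}-1\leq0\leq||\pi||_i$.
\end{proof}

\section{Cocompact lattices of classical groups}

In this section $G$ has type $B_r$, $C_r$ or $D_r$ with $r\geq5$, its $F$-rank is at least two, and $\Gamma$ is a cocompact lattice in $G$. The following is the arithmeticity theorem (\cite{Mar}, Chapter IX, and \cite{Ve}), combined with the classification of classical groups. The statement on the characteristic follows from Harder's theorem \cite{Ha} that the anisotropic simple groups over global function fields have type $A$.

\begin{theorem}\label{arith}
Such a lattice can exist only if $\mathrm{char}(F)=0$. There are a totally real number field $k$, a place $v$ with $k_v\cong F$, and a space $\VV$ with a form $h$, of one of the following kinds:
\begin{itemize}
\item[(O)] $\VV$ is a quadratic space over $D=k$, of dimension $2r$ or $2r+1$;
\item[(H)] $\VV$ is a Hermitian space of dimension $r$ over a quaternion division algebra $D$;
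\item[(S)] $\VV$ is a skew-Hermitian space of dimension $r$ over a quaternion division algebra $D$.
\end{itemize}
The isometry group of $\VV$ is compact at all the real places. If $\GG^{ad}$ is its connected adjoint group, then the adjoint group of $G$ is identified with $\GG^{ad}(k_v)$. The image of $\Gamma$ lies in $\GG^{ad}(k)$, and it is bounded in $\GG^{ad}(k_w)$ for each finite place $w\neq v$.
\end{theorem}

Let $\GG$ be the simply connected cover of $\GG^{ad}$, and let $\A=\End_D(\VV)$, with the adjoint involution $*$. For a finite place $w$, Morita equivalence writes $\A_w=\End_{\Delta_w}(V_w)$, where $V_w$ is a space as in the second section over $\Delta_w$. Here $\Delta_w$ is a quaternion algebra if $D$ ramifies at $w$, and $\Delta_w=k_w$ otherwise. The passage from $\VV$ to $V_w$ respects orthogonal sums. We take $V=V_v$.

\begin{lemma}\label{round}
Each bounded subgroup of $\GG^{ad}(k_w)$ fixes a norm on $V_w$ which has all its parameters in $\frac14\Z$.
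\end{lemma}

\begin{proof}
The subgroup fixes a point $\alpha$ of the building. Define $\varphi:\R\to\frac14\Z$ by $\varphi(t)=t$ if $t\in\frac14+\frac12\Z$, and let $\varphi(t)$ be the point of $\frac12\Z$ nearest to $t$ otherwise. This function is odd and non-decreasing, and $\varphi(t+\frac12)=\varphi(t)+\frac12$. The numbers $\omega(d)$ and $\frac12\omega(\mu)$ lie in $\frac12\Z$ for all $d\in\Delta_w^\times$ and $\mu\in k_w^\times$. So $\varphi\circ\alpha$ is a norm, and it is fixed by the subgroup. It splits along the same Witt basis as $\alpha$, with parameters $\varphi(t_i)$.
\end{proof}

Exchanging $e_i$ with $\pm f_i$ and rescaling these vectors, we can bring each parameter into $\{0,\frac14,\frac12\}$ if $\Delta_w=k_w$, and into $\{0,\frac14\}$ otherwise.

For each finite $w\neq v$ choose such a norm $\alpha_w$ fixed by $\Gamma$, and choose such a norm $\alpha_v$ fixed by $K$. Put $\OO_w=\OO(\alpha_w)$. Since $\Gamma$ is finitely generated, we can arrange that, for almost all $w$, the order $\OO_w$ is the completion of the endomorphism order of one lattice in $\VV$. Then each $g\in\GG(\Af)$ defines an order
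$$
\OO(g)=\{a\in\A;\ a\in g_w\OO_wg_w^{-1}\text{ for all finite }w\}.
$$

By a projection we mean an element $p=p^*=p^2$. Its rank is its reduced trace. Since $h$ is definite, projections are bounded at the real places, and so an order contains only finitely many of them. Put
$$
\Phi_u(g)=\text{the number of projections of rank $u$ in }\OO(g).
$$
This function is left invariant under $\GG(k)$, and right invariant under an open subgroup.

\begin{lemma}\label{commute}
Two projections $p,p'$ in an order of $\A$ commute.
\end{lemma}

\begin{proof}
At each real place, $y=pp'p$ is a self-adjoint operator on a Euclidean space, with spectrum in $[0,1]$. Its eigenvalues are algebraic integers all of whose conjugates lie in $[0,1]$. So they are $0$ or $1$, and $y^2=y$. For $x=(1-p)p'p$ we get $x^*x=y-y^2=0$. Thus $p'p=y$, and taking adjoints gives $pp'=y$.
\end{proof}

So the projections in an order form a finite Boolean algebra. We call its minimal non-zero elements atoms. Each projection in the order is a sum of atoms.

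\begin{proposition}\label{spectral}
Suppose that $\Phi_u$ is not constant on $\GG(\Af)$, and put $d=u/\sqrt\kappa$. Then $L^2(\Gamma\bs G)$ contains an infinite-dimensional irreducible unramified representation which is a quotient of $C_c^\infty(X_d)$.
\end{proposition}

\begin{proof}
Identify $X_d$ with the set of projections of rank $u$ in $\A_v$. Let $\mathcal U$ be the set of projections of rank $u$ in $\A$ which lie in $\OO_w$ for all finite $w\neq v$. It is stable under $\Gamma$, and it meets each compact subset of $X_d$ in a finite set. Therefore
$$
\Theta(f)(g)=\sum_{p\in\mathcal U}f(g^{-1}pg)
$$
defines a $G$-equivariant map $\Theta:C_c^\infty(X_d)\to C^\infty(\Gamma\bs G)$.

Let $f_0$ be the characteristic function of the compact open set $X_d\cap\OO_v$. Then $\Theta(f_0)$ is fixed by $K$, and its pull-back to $\GG(k_v)$ is the restriction of $\Phi_u$. By strong approximation (\cite{PR}, Theorem 7.12), $\GG(k)\GG(k_v)$ is dense in $\GG(\Af)$. So this restriction is not constant.

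The space $L^2(\Gamma\bs G)$ is a Hilbert sum of irreducible representations, and $\GG(k_v)$ acts trivially on the finite-dimensional ones. Hence $\Theta(f_0)$ has a non-zero component in an infinite-dimensional summand $\pi$. This component is fixed by $K$. Composing $\Theta$ with the projection to $\pi$, we get a surjection onto the smooth vectors of $\pi$.
\end{proof}

\section{Non-tempered spectrum for groups of large rank}

In this section $r\geq48$. We give $\Q^8$ the standard scalar product. It contains the two self-dual lattices $\Z^8$ and
$$
E_8=\{x\in\Z^8\cup(\tfrac12+\Z)^8;\ \textstyle\sum x_i\in2\Z\},
$$
which have the same completions at all odd primes. We shall use them to produce two different values of some $\Phi_u$.

\begin{lemma}\label{decomp}
There is a decomposition $\VV=(\Q^8\otimes_\Q\YY)\perp\RR$ such that $\End_D(\YY)$ has degree $8$ and $Y_w$ is hyperbolic for each finite place $w$.
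\end{lemma}

\begin{proof}
Let $\langle a\rangle$ be a line of $\VV$. Let $\YY$ be the sum of $8$ copies of $\langle a\rangle$ in case (O), and of $4$ copies in the other cases. In case (O), and in case (S) with $\Delta_w=k_w$, the space $Y_w$ is similar to a three-fold Pfister form, and so it is hyperbolic over $k_w$. In case (H) it is symplectic, or Hermitian of even dimension. In case (S) with $\Delta_w\neq k_w$ it has dimension $4$ and trivial discriminant. These spaces are also hyperbolic (\cite{Sch}, Chapter 10).

It remains to find $64$, respectively $32$, orthogonal copies of $\langle a\rangle$ in $\VV$. Let $\VV'$ be the orthogonal complement of those already found. It has dimension greater than $16$, and at each real place it is definite with the same sign as $\langle a\rangle$. So $\VV'\perp\langle-a\rangle$ is isotropic at every place. By the Hasse principle for isotropy (\cite{Sch}, Chapters 6 and 10) it is isotropic over $k$. Since $\VV'$ is anisotropic, it contains a copy of $\langle a\rangle$.
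\end{proof}

\begin{lemma}\label{two}
There are orders $\OO_Y\subset\End_D(\YY)$ and $\OO_R\subset\End_D(\RR)$ with the following property. For $E=\Z^8$ and for $E=E_8$ there exists $g^E\in\GG(\Af)$ such that $\OO(g^E)$ contains the projection $p_R$ onto $\RR$, and
$$
p_R\OO(g^E)p_R=\OO_R,\qquad (1-p_R)\OO(g^E)(1-p_R)=\End(E)\otimes_\Z\OO_Y .
$$
\end{lemma}

\begin{proof}
Choose lattices $L_Y\subset\YY$ and $L_R\subset\RR$ over a maximal order of $D$. Let $T$ be a finite set of finite places, containing the dyadic ones, outside which $\OO_w$ is the endomorphism order of the completion of $(\Z^8\otimes L_Y)\perp L_R$. For $w\notin T$ put $g^E_w=1$, and let the completions of $\OO_Y$ and $\OO_R$ be the endomorphism orders of the completions of $L_Y$ and $L_R$.

Let $w\in T$, and let $\ell_w$ be the Witt index of $V_w$. If $\Delta_w=k_w$, then $\ell_w\geq r-2\geq46$. The parameters of $\alpha_w$ take at most three values. When we collect them in groups of eight equal ones, at most $21$ are left over, and so we get at least four groups. If $\Delta_w\neq k_w$, then $\ell_w\geq(r-3)/2$, so that $\ell_w\geq23$. Now there are at most two values and at most $14$ parameters left over, and we get at least two groups. The numbers four and two are the Witt indices of $Y_w$ in the two cases.

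Choose a Witt basis of $Y_w$, and let $\nu_w$ be the norm which splits along it and has one parameter from each of the four, respectively two, groups. For a lattice $E\subset\Q^8$ with basis $x_1,\dots,x_8$, define a norm on $\Q^8\otimes Y_w$ by
$$
(E\otimes\nu_w)\big(\textstyle\sum x_i\otimes y_i\big)=\min_i\nu_w(y_i).
$$
It does not depend on the basis, and its order is $\End(E)\otimes\OO(\nu_w)$. By Witt's theorem there is an isometry $g_w$ of $V_w$ such that
$$
g_w\alpha_w=(\Z^8\otimes\nu_w)\perp\beta_w
$$
for some norm $\beta_w$ on $R_w$.

We may assume that $g_w$ comes from $\GG(k_w)$. In case (H) there is nothing to check. In the other cases the image of $\GG(k_w)$ is the common kernel of the determinant and the spinor norm. The space $R_w$ contains a hyperbolic plane, and the isometries of this plane already realize all the values of this pair of invariants. So we can correct $g_w$ by such an isometry, which only changes $\beta_w$. Let $g_w^{\Z^8}\in\GG(k_w)$ be a lift of $g_w$.

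Write $Y_w=Y^+\oplus Y^-$, where $Y^+$ is spanned by the vectors $e_i$ of the Witt basis and $Y^-$ by the vectors $f_i$. Let $x\in SL(8)$ act by $x\otimes1$ on $\Q^8\otimes Y^+$, by ${}^tx^{-1}\otimes1$ on $\Q^8\otimes Y^-$, and trivially on $R_w$. This is an action by isometries, and it lifts to $\GG$ because $SL(8)$ is simply connected. Take $x\in SL(8,\Q)$ with $x\Z^8=E_8$. Both lattices are self-dual, so also ${}^tx^{-1}\Z^8=E_8$. Therefore $g_w^{E_8}=xg_w^{\Z^8}$ satisfies
$$
g_w^{E_8}\alpha_w=(E_8\otimes\nu_w)\perp\beta_w .
$$
For $w\in T$ we take $\OO(\nu_w)$ and $\OO(\beta_w)$ as the completions of $\OO_Y$ and $\OO_R$. The assertions now hold at every finite place, and hence globally.
\end{proof}

\begin{lemma}\label{E8}
Each projection in $\End(E_8)\otimes\OO_Y$ has the form $1\otimes p$, with $p$ a projection in $\OO_Y$.
\end{lemma}

\begin{proof}
The ranks of the atoms are positive integers with sum $64$, so there are at most $64$ atoms. The rotation subgroup $W^+$ of the Weyl group of $E_8$ acts on the order by conjugation, commuting with $*$. So it permutes the atoms, and $-1$ acts trivially. The quotient $W^+/\{\pm1\}$ is the simple group $O_8^+(2)$, whose proper subgroups have index at least $120$ (\cite{Atlas}). Thus $W^+$ fixes every atom. It acts absolutely irreducibly on $\Q^8$, so every atom has the form $1\otimes p$ with $p\in\End_D(\YY)$. Taking a matrix entry in a basis of $E_8$, we see that $p\in\OO_Y$.
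\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\leq8$ be the smallest rank of a non-zero projection in $\OO_Y$, and let $p$ be one of this rank. By Lemma \ref{commute}, each projection in $\OO(g^E)$ is the sum of a projection in $\OO_R$ and a projection in $\End(E)\otimes\OO_Y$.

For $E=E_8$, the second summand is zero or has rank at least $8u$, by Lemma \ref{E8}. So $\Phi_u(g^{E_8})$ is the number of projections of rank $u$ in $\OO_R$. The order $\OO(g^{\Z^8})$ contains all of these, and also $\mathrm{diag}(1,0,\dots,0)\otimes p$. Hence
$$
\Phi_u(g^{\Z^8})>\Phi_u(g^{E_8}).
$$

Let $\pi$ be given by Proposition \ref{spectral}. We have $d\leq8<\ell$ and $\kappa d=\sqrt\kappa\,u\leq16$, while $\rho_1\geq r-1$ by \eqref{rho}. Lemma \ref{one} gives $||\pi||_1\geq\rho_1-16>0$, and so $\pi$ is not tempered. The last assertion of the theorem follows from Proposition \ref{all}.
\end{proof}

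\section{Non-tempered spectrum for $Sp(2n,F)$}

Now $G$ is $Sp(2n,F)$ or $PGSp(2n,F)$, with $n\geq5$. We are in case (H), with $r=n$. The algebra $D$ is totally definite and split at $v$, and $\GG=\GG_n$ is the isometry group of $\VV$. We shall show that the mean value of $\Phi_4$ lies strictly between $0$ and $1$.

In this case the points of the building at $w$ are exactly the norms which are self-dual for $h$ (see \cite{BT}). This holds also at dyadic places, because the form is alternating if $\Delta_w=k_w$, and because otherwise the reduced trace maps the maximal order of $\Delta_w$ onto the integers of $k_w$. On the anisotropic part such a norm is $\frac12\omega(h(x,x))$, which the function $\varphi$ of Lemma \ref{round} does not change. So the $\alpha_w$ are self-dual, and their stabilizers $K_w\subset\GG(k_w)$ are parahoric subgroups.

Write $q_w$ for the cardinality of the residue field at $w$. A self-dual norm with values in $\frac14\Z$ is determined up to isometry by its type, which is defined as follows.
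\begin{itemize}
\item If $\Delta_w=k_w$, the type is $(a,b,c)$, where $a,b,c$ are the numbers of parameters equal to $0,\frac14,\frac12$. Here $a+b+c=n$. The reductive quotient of $K_w$ is
$$
M_w=Sp(2a,q_w)\times GL(b,q_w)\times Sp(2c,q_w).
$$
\item If $\Delta_w\neq k_w$, the type is $(a,b)$, where $b$ is the number of parameters equal to $\frac14$ and $a=n-2b$. The reductive quotient of $K_w$ is
$$
M_w=U(a,q_w)\times Sp(2b,q_w^2).
$$
\end{itemize}
If $\OO_w$ contains a projection, then $\alpha_w$ splits along its image and kernel. The two restrictions are self-dual, and their types add up to the type of $\alpha_w$. Hence the $K_w$-orbits of projections in $\OO_w$ are classified by the type of the restriction to the image.

Let $n_k$ be the degree and $d_k$ the discriminant of $k$. For a finite group attached to the place $w$, let $|\ |'$ denote the part of its order prime to $q_w$. Put $K_f=\prod_wK_w$. Prasad's volume formula (\cite{Pr}; compare \cite{GHY}) reads
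\begin{equation}\label{mass}
\mass(\GG_n,K_f):=\frac{\mathrm{vol}(\GG_n(k)\bs\GG_n(\Af))}{\mathrm{vol}(K_f)}
=\prod_{i=1}^n\frac{|\zeta_k(1-2i)|}{2^{n_k}}\ \prod_w\frac{|Sp(2n,q_w)|'}{|M_w|'} .
\end{equation}
We denote Gaussian binomial coefficients by $\binom{n}{i}_q$.

\begin{lemma}\label{mean}
The mean value of $\Phi_4$ on $\GG(k)\bs\GG(\Af)$ is $R_n\prod_wS_w$, where
$$
R_n=\left|\frac{\zeta_k(-1)\zeta_k(-3)}{\zeta_k(3-2n)\zeta_k(1-2n)}\right|
$$
and $0<S_w\leq1$, with $S_w=1$ for almost all $w$. If $D$ ramifies at $w$, then $S_w\leq\frac32q_w^{4-2n}$.
\end{lemma}

\begin{proof}
Projections of rank $4$ correspond to subspaces of $D$-dimension $2$. Hermitian forms over $D$ are classified by their dimension and signatures, and over $k_w$ by their dimension. By Witt's theorem, $\GG(k)$ and each $\GG(k_w)$ act transitively on the respective sets of projections of rank $4$. The stabilizer is $\mathbf H=\GG_2\times\GG_{n-2}$.

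Unfolding the integral of $\Phi_4$, we find that its mean value is
$$
\sum_\tau\frac{\mass(\mathbf H,K_\tau)}{\mass(\GG,K_f)} .
$$
Here $\tau=(\tau_w)$ runs over the possible types of the restrictions of the $\alpha_w$ to the image of a projection of rank $4$ in $\OO_w$. The group $K_\tau$ is the product of the parahoric subgroups of $\GG_2$ and $\GG_{n-2}$ of type $\tau_w$ and of the complementary type. By \eqref{mass}, this sum is $R_n\prod_wS_w$, with the following local factors (we write $q$ for $q_w$).

If $\Delta_w=k_w$, then
$$
\binom n2_{q^2}S_w=\sum_{i+j+l=2}\binom ai_{q^2}\binom bj_q\binom cl_{q^2}.
$$
The right-hand side is positive. It is at most $\binom n2_{q^2}$, by the inequality $\binom bj_q\leq\binom bj_{q^2}$ and the $q$-Vandermonde identity. Equality holds for the type $(n,0,0)$, and so for almost all $w$.

If $\Delta_w\neq k_w$, then $\tau_w$ is $(2,0)$ or $(0,1)$, and
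\begin{equation}\label{ram}
\binom n2_{q^2}S_w=\frac{(q^a-(-1)^a)(q^{a-1}+(-1)^a)}{(q+1)(q^2-1)}+\frac{q^{4b}-1}{q^4-1}.
\end{equation}
The first term is non-zero exactly when $a\geq2$, and then it is at most $\frac32q^{2a-4}$. The second is non-zero exactly when $b\geq1$, and then it is at most $\frac32q^{4b-4}$. At least one of them is non-zero. If both are, then $2a$ and $4b$ are at most $2n-4$, and their sum is at most $3q^{2n-8}$. So in every case \eqref{ram} is at most $\frac32q^{2n-4}$. Finally, $\binom n2_{q^2}\geq q^{4n-8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sp}]
We use the functional equation
$$
|\zeta_k(1-2i)|=\zeta_k(2i)\,d_k^{2i-1/2}\left(\frac{2\,(2i-1)!}{(2\pi)^{2i}}\right)^{n_k}
$$
and the bounds $1\leq\zeta_k(s)\leq\zeta(s)^{n_k}$ for $s>1$. They give
$$
R_n\leq d_k^{8-4n}c_n^{\,n_k},\qquad c_n=\frac{6\,\zeta(2)\zeta(4)(2\pi)^{4n-8}}{(2n-3)!\,(2n-1)!}.
$$
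We have $c_5<23$, and $c_{n+1}/c_n\leq(2\pi)^4/(8\cdot9\cdot10\cdot11)<1$ for $n\geq5$.

If $k\neq\Q$, then Minkowski's bound gives $d_k\geq2^{n_k}$, so that $R_n\leq(23/2^{12})^{n_k}<1$. If $k=\Q$, then the definite algebra $D$ ramifies at some prime, and Lemma \ref{mean} bounds the mean value of $\Phi_4$ by $23\cdot\frac32\cdot2^{-6}<1$. In both cases the integer-valued function $\Phi_4$ has mean value strictly between $0$ and $1$. So it is not constant.

Let $\pi$ be given by Proposition \ref{spectral}, with $d=4<n$. If $G=PGSp(2n,F)$, then the restriction of $\pi$ to $Sp(2n,F)$ is a finite direct sum. One of the summands is unramified, and it has the same exponents as $\pi$. It is also infinite-dimensional, unitarizable and a quotient of $C_c^\infty(X_4)$. So in both cases the lower bound follows from Proposition \ref{all}, and the upper bound from Theorem \ref{upper}.
\end{proof}

The bounds on all the coordinates have a direct meaning for the complex. Let $G=Sp(2n,F)$, and let $I$ be the standard Iwahori subgroup. For a dominant cocharacter $\lambda=(\lambda_1,\dots,\lambda_n)$, the double coset $I\lambda(\varpi)I$ defines an operator $T_\lambda$ on the functions on the chambers of $\Gamma\bs\mathcal B$. Its degree is $d_\lambda=q^{2\langle\rho,\lambda\rangle}$. On a Ramanujan quotient its non-trivial eigenvalues would have modulus at most $d_\lambda^{1/2}$. Put $|\lambda|=\sum\lambda_i$.

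\begin{corollary}
Let $n\geq5$. For each cocompact lattice $\Gamma\subset Sp(2n,F)$ and each dominant $\lambda$, the operator $T_\lambda$ has an eigenvalue $z$ with
$$
d_\lambda\,q^{-4|\lambda|}\leq|z|\leq d_\lambda\,q^{-|\lambda|}.
$$
\end{corollary}

\begin{proof}
Take $\pi$ as in Theorem \ref{sp}. An unramified representation embeds in a principal series $\Ind_P^G\chi$ with $e(\chi)=-||\pi||$. Under the isomorphism of $\pi^I$ with the normalized Jacquet module, $T_\lambda$ acts as $q^{\langle\rho,\lambda\rangle}$ times $\lambda(\varpi)$ (see \cite{Ca}). So it has an eigenvalue of modulus $q^{\langle\rho+||\pi||,\lambda\rangle}$. Now apply the lower bound of Theorem \ref{sp} and the first inequality of Theorem \ref{upper}.
\end{proof}

\begin{remark}\label{four}
{\rm Theorem \ref{sp} does not extend to $n=4$, in the sense that there may be no non-trivial unramified constituent at all. Take $k=\Q$, let $D$ ramify at $2$ and $\infty$, and let $v$ be an odd prime. Take the type $(0,2)$ at $2$ and the type $(4,0,0)$ at all the other primes. Then $R_4=42$, and \eqref{ram} gives $S_2=17/357$. So $\Phi_4$ has mean value $2$. The type at $2$ excludes projections of rank $2$, so that $\Phi_4\leq2$ by Lemma \ref{commute}. Hence $\Phi_4=2$ everywhere, and each lattice in this genus is the sum of two binary lattices of the non-principal genus. The latter genus has one class \cite{HI}. So our genus also has one class, and the corresponding arithmetic subgroup of $Sp(8,\Q_v)$ acts transitively on $G/K$.}
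\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} Bannai, E., {\it Positive definite unimodular lattices with trivial automorphism groups}, Mem. Amer. Math. Soc. 85, no. 429 (1990).

\bibitem{BT} Bruhat, F. and Tits, J., {\it Sch\'emas en groupes et immeubles des groupes classiques sur un corps local II: groupes unitaires}, Bull. Soc. Math. France 115 (1987), 141--195.

\bibitem{BLS} Burger, M., Li, J.-S. and Sarnak, P., {\it Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992), 253--257.

\bibitem{CSZ} Cartwright, D. I., Sol\'e, P. and \.Zuk, A., {\it Ramanujan geometries of type $\tilde A_n$}, Discrete Math. 269 (2003), 35--43.

\bibitem{Ca} Casselman, W., {\it The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980), 387--406.

\bibitem{CL} Chenevier, G. and Lannes, J., {\it Automorphic forms and even unimodular lattices}, Springer, 2019.

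\bibitem{Atlas} Conway, J. H., Curtis, R. T., Norton, S. P., Parker, R. A. and Wilson, R. A., {\it Atlas of finite groups}, Oxford University Press, 1985.

\bibitem{DMZ} Dalal, R., M\'inguez, A. and Zou, J., {\it Ramanujan complexes from unitary groups over number fields}, preprint.

\bibitem{EP} Evra, S. and Parzanchevski, O., {\it Ramanujan complexes and golden gates in $PU(3)$}, Geom. Funct. Anal. 32 (2022), 193--235.

\bibitem{Fi} First, U. A., {\it The Ramanujan property for simplicial complexes}, preprint, 2016.

\bibitem{GHY} Gan, W. T., Hanke, J. and Yu, J.-K., {\it On an exact mass formula of Shimura}, Duke Math. J. 107 (2001), 103--133.

\bibitem{Ha} Harder, G., {\it \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975), 125--138.

\bibitem{HI} Hashimoto, K. and Ibukiyama, T., {\it On class numbers of positive definite binary quaternion hermitian forms II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981), 695--699.

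\bibitem{HW} Helminck, A. G. and Wang, S. P., {\it On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993), 26--96.

\bibitem{HPS} Howe, R. and Piatetski-Shapiro, I., {\it A counterexample to the ``generalized Ramanujan conjecture'' for (quasi-)split groups}, Proc. Sympos. Pure Math. 33, part 1 (1979), 315--322.

\bibitem{Ka} Kamber, A., {\it $L_p$-expander complexes}, preprint, 2017.

\bibitem{Kn} Kneser, M., {\it Zur Theorie der Kristallgitter}, Math. Ann. 127 (1954), 105--106.

\bibitem{Li} Li, W.-C. W., {\it Ramanujan hypergraphs}, Geom. Funct. Anal. 14 (2004), 380--399.

\bibitem{LLP} Lubetzky, E., Lubotzky, A. and Parzanchevski, O., {\it Random walks on Ramanujan complexes and digraphs}, J. Eur. Math. Soc. 22 (2020), 3441--3466.

\bibitem{Lu} Lubotzky, A., {\it High dimensional expanders}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, vol. I, 705--730.

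\bibitem{LPS} Lubotzky, A., Phillips, R. and Sarnak, P., {\it Ramanujan graphs}, Combinatorica 8 (1988), 261--277.

\bibitem{LSV} Lubotzky, A., Samuels, B. and Vishne, U., {\it Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. 149 (2005), 267--299.

\bibitem{Mac} Macdonald, I. G., {\it Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. 2, Madras, 1971.

\bibitem{Mar} Margulis, G. A., {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{PR} Platonov, V. and Rapinchuk, A., {\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pr} Prasad, G., {\it Volumes of $S$-arithmetic quotients of semi-simple groups}, Publ. Math. IH\'ES 69 (1989), 91--117.

\bibitem{Ra} Rallis, S., {\it Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982), 469--515.

\bibitem{Sa} Sakellaridis, Y., {\it On the unramified spectrum of spherical varieties over $p$-adic fields}, Compositio Math. 144 (2008), 978--1016.

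\bibitem{Sch} Scharlau, W., {\it Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{T09} Tadi\'c, M., {\it On reducibility and unitarizability for classical $p$-adic groups, some general results}, Canad. J. Math. 61 (2009), 427--450.

\bibitem{T} Tadi\'c, M., {\it Some bounds on unitary duals of classical groups -- non-archimedean case}, arXiv preprint, January 2016.

\bibitem{Ve} Venkataramana, T. N., {\it On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988), 255--306.

\end{thebibliography}
\end{document}
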